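\documentclass[11pt]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\CAT}{\mathrm{CAT}}

\begin{document}

\title{A Rips construction with Kazhdan kernel of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hyperbolic group, Rips construction, Kazhdan property (T),
finiteness properties, fibering}
\subjclass[2020]{20F67, 20F65, 20F28, 22D55}

\begin{abstract}
We construct short exact sequences $1\to N\to G\to\Z\to 1$ in which $G$
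is a torsion--free hyperbolic group and $N$ is an infinite group with
Kazhdan property (T) and a finite classifying space. The group $N$ has no
nontrivial finite quotients. It can be chosen to be a quotient of any
group with a triangular presentation of large girth, and to contain the
fundamental group of any finite locally $\CAT(-1)$ $2$--complex. As an
application we obtain a Kazhdan group with a finite classifying space that
has no Baumslag--Solitar subgroups and is not hyperbolic.
\end{abstract}
\maketitle

\section{Introduction and main results}

The Rips construction \cite{Rips} includes an arbitrary finitely presented
group $Q$ in a short exact sequence
$$
1\to N\to G\to Q\to 1
$$
with $G$ hyperbolic and $N$ finitely generated. There is much freedom in
the choice of $N$. Ollivier and Wise \cite{OW} gave it Kazhdan property
(T), and Belegradek and Osin \cite{BO} made it a quotient of any
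prescribed non--elementary hyperbolic group. These constructions provide
no finiteness beyond finite generation. Indeed, if $G$ is
two--dimensional and $Q$ is infinite, then an infinite Kazhdan kernel is
never finitely presented \cite{Bie}.

Non--hyperbolic kernels with better finiteness properties have come from a
different source, namely Morse theory for maps to the circle
\cite{Bra,LP,IMN}. The strongest of these properties is to be {\it of
finite type}, that is, to have a finite classifying space. The first
non--hyperbolic subgroup of finite type in a hyperbolic group was found by
Italiano, Martelli and Migliorini \cite{IMM}, by filling the cusps of a
hyperbolic $5$--manifold that fibers over the circle; see \cite{Mar,Guo}
for further fibered manifolds. Examples of this kind leave little freedom
to prescribe the kernel. Those of \cite{IMM} are virtually special for
suitable fillings \cite{GM}, and then contain no infinite Kazhdan subgroups.

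We show that for $Q=\Z$ one can have both finite type and control of the
kernel. A finite presentation is {\it triangular} if all its relators have
length three. Its {\it incidence graph} has a vertex for each generator, a
vertex for each relator, and an edge for each occurrence of a generator in
a relator. We say that the presentation has {\it girth at least $g$} if
this graph contains a cycle, but no cycle with fewer than $g$ edges.

\begin{thm}\label{main}
There is a constant $g$ with the following property. Let $H$ be a group
with a triangular presentation of girth at least $g$, and let $L$ be the
fundamental group of a finite piecewise hyperbolic locally $\CAT(-1)$
$2$--complex. Then there is a short exact sequence
\begin{equation}\label{seq}
1\to N\to G\to \Z\to 1
\end{equation}
such that
\begin{enumerate}
\item[(a)] $G$ is torsion--free and hyperbolic.
\item[(b)] $N$ is infinite and has a finite $4$--dimensional classifying
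space.
\item[(c)] $N$ is a quotient of $H$, and $L$ embeds into $N$.
\item[(d)] $N$ has property \textup{(T)} and has no nontrivial finite
quotients.
\item[(e)] The induced map $\Z\to\Out(N)$ is injective and its image has
finite index.
\end{enumerate}
\end{thm}

Triangular presentations of any given girth exist (Lemma \ref{kazhdan}),
so we obtain the following. Further consequences are given in Section 3.

\begin{cor}
There is a hyperbolic group with an infinite normal subgroup of infinite
index that has property \textup{(T)} and a finite classifying space.
\end{cor}

Adding relators to $G$ one at a time, as in \cite{Rips,OW,BO}, does not
preserve finite type of the kernel. We replace each relator by a copy of a
$4$--dimensional complex $F$ with a homeomorphism whose mapping torus has
hyperbolic fundamental group, and each generator by an invariant
$2$--dimensional subcomplex of $F$. Three such subcomplexes contain the
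sides of a triangle in $F$, so attaching a copy of $F$ imposes a relation
of length three, while the homeomorphism extends over the result. The
copies are assembled in the manner of graphical small cancellation theory
(cf.\ \cite{OW}).

\begin{rem}
The complex $F$ is a branched cover of the fiber described by Martelli
\cite{Mar}. We use two of his results, stated as (M1) and (M2) below; the
proof of (M2) in \cite{Mar} is computer assisted. The absence of finite
quotients in (d), and nothing else, depends on the complex of Sandhu and
Thom \cite{ST}, which builds on the non--residually finite hyperbolic
group of \cite{OAI}. Theorem \ref{main} does not cover arbitrary $H$ and
$Q$, as the finitely generated version in \cite{BO} does; see Question
\ref{q}.
\end{rem}

\section{Proof of Theorem \ref{main}}

Suppose that each generator $x$ of a triangular presentation is given a
{\it length} $0<\ell(x)\le 1$, so that the lengths of the three letters of
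each relator are the sides of an acute Euclidean triangle. An edge of the
incidence graph then corresponds to a side of one of these triangles. We
give it length $\pi/2-a$, where $a$ is the angle opposite to that side.

A metric graph is {\it sparse} if all its cycles are longer than $2\pi$.
Two of its subsets are {\it far apart} if the distance between them is
greater than $2\pi$, possibly infinite. A presentation with lengths as
above is {\it sparse} if its incidence graph is. We deduce Theorem
\ref{main} from the following statement.

\begin{thm}\label{key}
There is a constant $m$ with the following property. Let $\PP$ be a sparse
presentation of a group $E$, and let $x_1,\dots,x_m$ be generators of
length $1$ that are pairwise far apart. Then there are a hyperbolic group
$G=N\rtimes\Z$ and a homomorphism $\xi\colon E\to N$ such that
\begin{enumerate}
\item[(i)] $N$ is infinite and has a finite $4$--dimensional classifying
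space;
\item[(ii)] $N$ is generated by $\xi(x_1),\dots,\xi(x_m)$;
\item[(iii)] if $\PP$ is the disjoint union of presentations $\PP_1$ and
$\PP_2$, and all $x_i$ belong to $\PP_2$, then $\xi$ is injective on the
group presented by $\PP_1$.
\end{enumerate}
\end{thm}

\medskip
\paragraph{\bf The building block.}
The next proposition lists everything that we need to know about $F$.

\begin{prop}\label{block}
There exist a finite aspherical $4$--dimensional cell complex $F$ with
$\pi_1F\ne1$, a homeomorphism $\Phi$ of $F$, a group $\A$ of
homeomorphisms of $F$ commuting with $\Phi$, a family of connected
subcomplexes called \emph{sheets}, and a family of paths called
\emph{arcs}, with the properties below. We call the vertices of $F$
\emph{nodes} and denote the universal cover of $F$ by $X$. A sheet of $X$
is a component of the preimage of a sheet of $F$.
\begin{enumerate}
\item[(F1)] Sheets are aspherical and $\pi_1$--injective. Distinct sheets
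meet only in nodes, and two distinct sheets of $X$ share at most one node.
\item[(F2)] Each arc joins two distinct nodes and lies in exactly one
sheet. Every edge of $F$ is an arc, and every sheet contains an edge. The
group $\A$ permutes nodes, sheets and arcs, and is transitive on oriented
arcs. The map $\Phi$ fixes each node and preserves each sheet.
\item[(F3)] $F$ has a triangular $2$--cell $\tau$ whose sides lie in three
distinct sheets $C_1,C_2,C_3$. Each vertex of $\tau$ lies on only two of
these sheets.
\item[(F4)] The group $P=\pi_1F\rtimes_\Phi\Z$, which acts on $X$, is
hyperbolic, and the stabilizers of sheets are quasiconvex. If
$1\ne\gamma\in P$, then all the nodes and sheets of $X$ preserved by
$\gamma$ have a common point.
\end{enumerate}
\end{prop}

\begin{proof}
{\it Step 1: a flat orbifold.} Put $\zeta=e^{2\pi i/5}$,
$\lambda=-\zeta^2-\zeta^3$, $\delta=\zeta-\bar\zeta$, $R=\Z[\zeta]$ and
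$V=R\otimes\R\cong\R^4$. The units of $R$ are the numbers
$\pm\zeta^k\lambda^n$, and $R/\delta R=\mathbb F_5$. Let $W^+$ be the
group of all maps $z\mapsto uz+b$ and $z\mapsto u\bar z+b$ of $V$, where
$u$ is a unit and $b\in R$. The maps with $u=\zeta^k$ and $b\in\delta R$
form a crystallographic normal subgroup $W$. We have
$W^+/W\cong\mathbb F_5\rtimes\langle-1,\lambda\rangle$, and
$\langle\lambda^4\rangle$ is a central subgroup of finite index in this
quotient.

The fixed points of the elements of order $5$ in $W$ are the points of
$R$. The fixed sets of the involutions in $W$ are the planes
$a+\zeta^k(\Z[\lambda]\otimes\R)$, $a\in R$, which we call {\it mirrors}.
A common point of two mirrors is fixed by an element of order $5$, so it
lies in $R$. If $a\in R$ and $u$ is a unit, the segment $[a,a+u]$ lies in
a mirror and meets $R$ only at its endpoints, which are distinct modulo
$\delta$. We call it a {\it unit segment}. The group $W^+$ is transitive
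on oriented unit segments.

The simplices with vertices
$$
a,\quad a+\zeta^{i_1},\quad a+\zeta^{i_1}+\zeta^{i_2},\quad\dots,\quad
a+\zeta^{i_1}+\dots+\zeta^{i_4},
$$
where $a\in R$ and $i_1,\dots,i_4$ are distinct modulo $5$, form a
$W$--invariant triangulation of $V$. It is the Coxeter complex of type
$\widetilde A_4$. A sum of one, two, three or four distinct powers of
$\zeta$ is a unit, so all edges are unit segments. The vertices of a
simplex have distinct residues modulo $\delta$, and $W$ preserves
residues. Hence the mirrors are subcomplexes and $V/W$ inherits a cell
structure with five vertices.

{\it Step 2: Martelli's results.} After the substitution
$z\mapsto\delta z$, the quotient $V/W$ is the flat orbifold
$\mathsf T/D_{10}$ of \cite{Mar}. Let $O$ be the complement of its five
vertices and let $T\subset O$ be the image of the mirrors. We use the
following facts (\cite[Theorems 6 and 7]{Mar} and the proof of
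\cite[Theorem 2]{Mar}).
\begin{enumerate}
\item[(M1)] There is a triple cover $F^\circ\to O$, branched with order
$3$ along $T$, to which multiplication by $\lambda$ lifts. The mapping
torus $M$ of the lift is a hyperbolic $5$--manifold of finite volume.
\item[(M2)] Some finite cover of $F^\circ$, with the length metric lifted
from $V/W$, has locally $\CAT(0)$ completion.
\end{enumerate}
Property (M2) passes to further finite covers, since a cover of a
$\CAT(1)$ link is $\CAT(1)$.

The universal cover $U$ of $F^\circ$ is the universal orbifold cover of
$O$ with cone order $3$ along $T$. Let $\Delta$ be the deck group of
$U\to O$, and let $\Gamma$ be the group of all lifts to $U$ of the
elements of $W^+/W$. Then $\Gamma/\Delta=W^+/W$, and $\pi_1M$ has finite
index in $\Gamma$. In particular $\Gamma$ is residually finite.

Choose a finite index normal subgroup $\Gamma_0$ of $\Gamma$ that lies in
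$\pi_1M$ and maps into $\langle\lambda^4\rangle$, and put
$\Delta_0=\Gamma_0\cap\Delta$. Let $F$ be the completion of $U/\Delta_0$,
with the cell structure lifted from $V/W$. Then $\pi_1F=\Delta_0/S$, where
$S$ is generated by the intersections of $\Delta_0$ with the cusp
subgroups of $\pi_1M$. The quotient of a cusp subgroup by such an
intersection is virtually cyclic. If $\Gamma_0$ is small enough, then $F$
is locally $\CAT(0)$ by (M2), and $\pi_1M/S$ is hyperbolic by the Dehn
filling theorem \cite{Osin}. Thus $F$ is aspherical and
$\bar\Gamma=\Gamma/S$ is hyperbolic. Since $F$ is a manifold away from the
nodes, $H_4(F;\Z/2)\neq0$, and so $\pi_1F\ne1$.

Let $\A=\Gamma/\Delta_0$. Its subgroup $\Gamma_0/\Delta_0$ is infinite
cyclic. It is central, because
$[\Gamma,\Gamma_0]\le\Gamma_0\cap\Delta$. Define the arcs to be the lifts
to $F$ of the images of unit segments in $V/W$. The deck group is
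transitive on the lifts of a given segment, so $\A$ is transitive on
oriented arcs.

{\it Step 3: sheets.} The group $\bar\Gamma$ acts on the $\CAT(0)$ space
$X$, and its normal subgroup $\bar\Delta=\Delta/S$ acts properly by
isometries. A point of $X$ other than a node has
$\bar\Delta$--stabilizer of order $3$ if it lies over $T$, and trivial
stabilizer otherwise. Define the sheets of $X$ to be the fixed sets of
these stabilizers of order $3$. They are convex subcomplexes. Each point
over $T$ lies in exactly one of them, and hence so does each arc. Thus two
distinct sheets meet only in nodes, and by convexity in at most one node.

Let $C$ be the fixed set of such an element $\mu$, and suppose that
$h\in\pi_1F$ and $hC\cap C\neq\emptyset$. The element
$\mu^{-1}h\mu h^{-1}$ belongs to $\pi_1F$ and fixes a point. Therefore it
is trivial and $hC=C$. We define the sheets of $F$ as the images of the
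sheets of $X$, and (F1) follows. We get (F2) by taking for $\Phi$ a
nontrivial element of $\Gamma_0/\Delta_0$ that fixes all nodes and
preserves all sheets.

{\it Step 4: the triangle.} Let $\tilde\tau\subset X$ be a lift of the
simplex with vertices $0,1,1+\zeta$, and let $\tau$ be its image in $F$.
This simplex is not contained in a mirror, so the interior of $\tilde\tau$
meets no sheet. Straight segments through this interior are geodesics. By
convexity, the sides of $\tilde\tau$ lie in three distinct sheets, and no
vertex lies on the sheet of the opposite side. The three sheets meet
pairwise, so their images in $F$ are distinct by Step 3.

Lift $\tilde\tau$, with its vertices removed, to $U$. Let $\mu\in\Delta$
be an element of order $3$ fixing one side, and let $\Gamma_v\le\Gamma$ be
the stabilizer of the opposite vertex $v$ in the completion of $U$. We
have just seen that $\mu\notin\Gamma_v$. The group $\Gamma_v$ is a finite
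extension of a cusp subgroup of $\pi_1M$, so it contains with finite index
the centralizer in $\pi_1M$ of a parabolic translation. Hence it is closed
in the profinite topology of $\Gamma$. After shrinking $\Gamma_0$, which
preserves everything above, we have $\mu\notin\Gamma_v\Gamma_0$ for each
of the three sides. Then $\mu$ does not fix the image of $v$ in $F$, while
it fixes pointwise the sheet of the opposite side. This proves (F3).

{\it Step 5: stabilizers.} The group $P$ is torsion--free and has finite
index in $\bar\Gamma$, so it is hyperbolic. The stabilizer of a sheet in
$\bar\Gamma$ is the normalizer of a subgroup of order $3$. It is
quasiconvex because centralizers in hyperbolic groups are
\cite[III.$\Gamma$.4.14]{BH}.

All nodes are equivalent under $\bar\Gamma$, so by Step 4 each lies on at
least two sheets. Hence each node, like each sheet, is the fixed set of
its pointwise stabilizer in $\bar\Delta$, which is a finite group. If
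$1\ne\gamma\in P$ preserves a node or a sheet, then a nontrivial power of
$\gamma$ centralizes this finite group. In a hyperbolic group, the
elements of finite order that commute with a nontrivial power of a given
element of infinite order form a finite subgroup. So all the finite groups
in question generate a finite subgroup of $\bar\Delta$. It fixes a point
of $X$, which proves (F4).
\end{proof}

\medskip
\paragraph{\bf Gluing the blocks.}
Fix a sheet $\Sigma\subset F$. A {\it chart} is a homeomorphism from
$\Sigma$ onto a sheet that is the restriction of an element of $\A$.
Charts commute with $\Phi$. By (F2), any oriented arc of $\Sigma$ is sent
to any given oriented arc of $F$ by some chart.

A {\it pattern} consists of a finite set of {\it labels} $x$, each with a
length $\ell(x)>0$, and a nonempty finite set of {\it blocks}. Each block
assigns a label and a chart to every sheet of $F$. We require that every
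label be used, and that for each block $p$
\begin{itemize}
\item the lengths of the labels of $C_1,C_2,C_3$ are the sides of an acute
Euclidean triangle, and
\item the label of every other sheet has the largest of these three
lengths.
\end{itemize}
Let $D(p)$ be the diameter of the circumcircle of this triangle. If the
sheet $C$ has label $x$ in $p$, define $a(p,C)\in(0,\pi/2)$ by
$\ell(x)=D(p)\sin a(p,C)$. Thus the $a(p,C_i)$ are the angles of the
triangle, and every other $a(p,C)$ equals the largest of them.
Consequently, for distinct sheets $C,C',C''$ of $F$,
\begin{equation}\label{angles}
a(p,C)+a(p,C')>\pi/2,\qquad a(p,C)+a(p,C')+a(p,C'')\ge\pi .
\end{equation}
The {\it incidence graph} $I$ of the pattern has the labels and blocks as
vertices. For each pair $(p,C)$ it has an edge of length $\pi/2-a(p,C)$
joining $p$ to the label of $C$.

To a pattern we associate a space $Y$. Take a copy $\Sigma_x$ of $\Sigma$
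for each label $x$, and identify all nodes of all these copies to one
point $o$. For each block, attach a copy of $F$ by identifying each sheet,
through its chart, with the copy $\Sigma_x$ given by its label. The maps
$\Phi$ on the pieces define a homeomorphism of $Y$. Let $N=\pi_1(Y,o)$,
and let $G=N\rtimes\Z$ be the fundamental group of the mapping torus.

\begin{prop}\label{glue}
If $I$ is sparse, then $Y$ is aspherical, $\pi_1F$ embeds into $N$, and
$G$ is hyperbolic.
\end{prop}

\begin{proof}
{\it Step 1: a complex of groups.} Consider the following diagram of
spaces. It has a point for $o$, a copy of $\Sigma$ for each label, and a
copy of $F$ for each block. Its maps are the inclusions of the point as
each node of each copy, and the charts. Let $B$ be the $2$--complex
underlying the diagram. It has a triangle with vertices $o,x,p$ for each
triple $(p,C,v)$, where $C$ is a sheet with label $x$ in the block $p$ and
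$v$ is a node of $C$. Since sheets are subcomplexes meeting only in nodes,
the natural map from the homotopy colimit of the diagram to $Y$ is a
homotopy equivalence. It commutes with $\Phi$.

Passing to mapping tori, we get a diagram of aspherical spaces and
$\pi_1$--injective maps. It defines a complex of groups over $B$ with
fundamental group $G$ \cite{Hae}, whose local groups are $\Z$,
$\pi_1\Sigma\rtimes\Z$ and $P$. The links in its local developments are as
follows.
\begin{itemize}
\item At a block, the link is the incidence graph of nodes and sheets of
$X$.
\item At a label $x$, it is the complete bipartite graph between the nodes
of the universal cover of $\Sigma$ and the pairs $(p,C)$ with label $x$.
\item At $o$, it is a finite graph $\Lambda$ with vertices $(x,v)$ and
$(p,v)$ and edges $(p,C,v)$, where $v$ denotes a node of $\Sigma$, $F$ or
$C$ respectively.
\end{itemize}
Forgetting $v$ defines a locally injective map $\Lambda\to I$.

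{\it Step 2: curvature.} For small $\e>0$, make the triangle $(p,C,v)$ a
hyperbolic triangle with a right angle at $x$ and with
$$
\sinh|ox|=\e\,\ell(x),\qquad \sinh|op|=\e D(p).
$$
These metrics agree on common edges. The angle at $p$ is exactly $a(p,C)$,
and the angle at $o$ tends to $\pi/2-a(p,C)$ as $\e\to0$. We check that
all cycles in links have length at least $2\pi$.

At a label this is clear. At $o$ it holds for small $\e$, because
$\Lambda$ is finite and immerses into the sparse graph $I$. A cycle in the
link of a block $p$ passes through $k$ sheets of $X$, and $k\ge3$ by (F1).
Its length is twice the sum of the $k$ corresponding numbers $a(p,C)$.
Consecutive sheets meet, so they have distinct images in $F$. The second
inequality in (\ref{angles}) settles the case $k=3$, and the first settles
the case $k\ge4$.

By \cite[III.$\mathcal C$.4.17]{BH} the complex of groups is developable,
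and its universal development $Z$ is $\CAT(-1)$. In particular $\pi_1F$
embeds into $N$. The universal cover of the homotopy colimit is a union of
contractible spaces over the cells of the contractible complex $Z$. Hence
$Y$ is aspherical.

{\it Step 3: hyperbolicity.} We use Martin's combination theorem
(\cite{M1}, see \cite[Theorem 1.4]{M2}). It states that the fundamental
group of a developable complex of groups over a finite simplicial complex
is hyperbolic, provided that the local groups are hyperbolic, the local
maps are quasiconvex embeddings, the development is $\CAT(0)$ and
hyperbolic, and there is a bound on the distance between two points fixed
by an infinite subgroup. After subdividing $B$, only the last condition
remains to be checked.

Call the vertices of $Z$ over $o$, over labels and over blocks
respectively nodes, sheets and blocks. Let $1\ne\gamma\in G$. Its fixed
set is a convex subcomplex of $Z$. If $\gamma$ fixes a sheet, then it
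fixes all adjacent blocks, of which there is at least one. If $\gamma$
fixes a block, then by (F1) and (F4) the fixed neighbors of that block
either consist of one node and some sheets through it, or consist of at
most one sheet.

It follows that if $\gamma$ fixes a node $v$, then every fixed neighbor of
a fixed vertex in the star of $v$ is again in that star. So the whole
fixed set lies in the star of $v$. In the same way, if $\gamma$ fixes a
sheet but no node, the fixed set lies in the star of that sheet. In the
remaining case the fixed set has at most one point. Thus the fixed sets of
nontrivial elements have uniformly bounded diameter.
\end{proof}

An oriented arc $\beta$ of $\Sigma$ and a label $x$ determine a loop in
$Y$, whose class we denote by $\beta_x\in N$. Let $\mathcal E$ be the set
of edges of $\Sigma$, with fixed orientations, and fix
$\alpha\in\mathcal E$. By (F2), $F$ is obtained from the union of its
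sheets by attaching cells of dimension at least $2$. Therefore
\begin{equation}\label{gen}
N=\langle\,\beta_x\mid \beta\in\mathcal E,\ x\text{ a label}\,\rangle .
\end{equation}
Suppose that a block has labels $x,y,z$ on $C_1,C_2,C_3$, and that its
charts send oriented arcs $\beta,\beta',\beta''$ to the three consecutive
sides of $\tau$. Then
\begin{equation}\label{rel}
\beta_x\beta'_y\beta''_z=1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{key}]
Let $q$ be the number of sheets of $F$, and put $s=|\mathcal E|$ and
$t=s(q-1)$. Let $b$ be an upper bound for the number of vertices within
$12$ edges of a given vertex in a graph of valence at most
$\max(q,2t+s)$. We set $m=2tb$.

{\it Step 1: the initial pattern.} Take the generators of $\PP$ as labels.
For each relator $x^{\e_1}y^{\e_2}z^{\e_3}$ take a block with labels
$x,y,z$ on $C_1,C_2,C_3$, whose charts send
$\alpha^{\e_1},\alpha^{\e_2},\alpha^{\e_3}$ to the consecutive sides of
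$\tau$. Give each of the other sheets of the block a new label of the
required length, used nowhere else, and any chart. The resulting incidence
graph $I_0$ is obtained from that of $\PP$ by adding leaves. So it is
sparse and $x_1,\dots,x_m$ are still pairwise far apart.

By (\ref{rel}), for every pattern containing these labels and blocks the
rule $\xi(x)=\alpha_x$ defines a homomorphism $E\to N$. Write
$N'=\langle\xi(x_1),\dots,\xi(x_m)\rangle$, and call a label $u$
{\it good} if $\ell(u)=1$ and $\alpha_u\in N'$. We shall enlarge the
pattern until $N'=N$.

Given a label $x$ with $\ell(x)\le1$ and $t$ other labels that are good,
we {\it resolve} $x$ as follows. For each $\beta\in\mathcal E$ we add a
block with label $x$ on $C_1$ and with $q-1$ of the good labels on the
other sheets, using each of the $t$ labels once. The chart of $C_1$ sends
$\beta$ to the first side of $\tau$, and the charts of $C_2,C_3$ send
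$\alpha$ to the other sides. This is allowed because the triangle with
sides $\ell(x),1,1$ is acute. By (\ref{rel}), we now have $\beta_x\in N'$
for all $\beta\in\mathcal E$. No labels have been created, and the
incidence graph has changed by attaching a tree along $x$ and the $t$ good
labels.

{\it Step 2: creating many good labels.} We maintain a set $\mathcal U$ of
good labels, initially $\{x_1,\dots,x_m\}$. At each step we create a label
of length $1$, resolve it using $t$ members of $\mathcal U$, and add it to
$\mathcal U$. We claim that this can be repeated indefinitely so that the
incidence graph stays sparse and no member of $\mathcal U$ is used in more
than $2t$ resolutions of other labels.

At any stage the incidence graph is $I_0\cup J$, where $J$ consists of
$\mathcal U$ and the new blocks with their edges. We have
$I_0\cap J=\{x_1,\dots,x_m\}$. The edges of $J$ have length $\pi/6$, and
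its valence is at most $\max(q,2t+s)$. A shortest path of length at most
$2\pi$ between two members of $\mathcal U$ lies in $J$, since the $x_i$
are far apart in $I_0$. Thus each member of $\mathcal U$ is far from all
but at most $b$ members.

The total number of uses so far is less than $t|\mathcal U|$. So at least
$|\mathcal U|/2\ge tb$ members have been used fewer than $2t$ times, and
among these we can choose $t$ that are pairwise far apart. We use them to
resolve the next label. Every new cycle contains a path of the previous
graph between two of the chosen labels, so it is longer than $2\pi$. This
proves the claim.

{\it Step 3: resolving the initial labels.} Let $n_0$ be the number of
labels in $I_0$. At most $mb$ members of $\mathcal U$ are within $2\pi$ of
$I_0$. Hence we may continue Step 2 until $\mathcal U$ contains $tn_0$
labels that are far from $I_0$ and from each other. We use them to resolve
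the $n_0$ labels of $I_0$, and denote the final incidence graph by $I$.

Each of the chosen labels meets exactly one edge added in this step. Each
block added in this step has only one neighbor in $I_0$. So a
non--backtracking path that runs through such a block also runs through a
chosen label. Beyond that label it must travel more than $2\pi$ in
$I_0\cup J$ before it reaches $I_0$ or uses an added edge again. We
conclude that $I$ is sparse, and also that
\begin{equation}\label{convex}
\begin{minipage}{0.85\textwidth}
a non--backtracking path in $I$ of length at most $2\pi$ with endpoints in
$I_0$ uses no edge added in Step 3.
\end{minipage}
\end{equation}
Every label has now been resolved, so $N=N'$ by (\ref{gen}). The space $Y$
is built from finitely many cells of dimension at most $4$, so it has the
homotopy type of a finite $4$--complex. Proposition \ref{glue} now gives
(i) and the hyperbolicity of $G$.

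{\it Step 4: injectivity.} Let $K_1$ be the presentation complex of
$\PP_1$ and let $I_1\subset I$ be the incidence graph of $\PP_1$. The
restriction of $\xi$ to $\pi_1K_1$ is induced by the map $K_1\to Y$ that
sends each edge to a copy of $\alpha$ and each $2$--cell to a copy of
$\tau$. This is a map of diagrams of spaces. Hence, after subdividing
$K_1$ barycentrically, it induces a $\xi$--equivariant map
$f\colon\widetilde K_1\to Z$ that takes simplices isomorphically to
simplices. Give the simplices of $\widetilde K_1$ the metrics of their
images. We show that the map induced by $f$ on each vertex link is
injective, and that any two points of its image at distance less than
$\pi$ are joined within the image by a shortest path.

At the center of a $2$--cell, the image is the hexagon formed by the nodes
and sheets of a lift of $\tau$. It has length exactly $2\pi$, so it is
isometrically embedded. At the midpoint of an edge, the image is a
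complete bipartite subgraph spanned by the two endpoints of a lift of
$\alpha$ and some pairs $(p,C)$, and the assertion is clear.

The link of the vertex of $K_1$ embeds into $\Lambda$, because the
endpoints of an arc are distinct. By the last assertion of (F3), its image
is a union of components of the preimage of $I_1$ under $\Lambda\to I$. A
non--backtracking path of length less than $\pi$ in $\Lambda$ with
endpoints in this image projects to a non--backtracking path in $I$ with
endpoints in $I_1$. By (\ref{convex}) the projection lies in $I_0\cup J$.
Since $I_1$ contains no $x_i$, the components of $I_0\cup J$ that meet
$I_1$ are obtained from $I_1$ by adding leaves. So the projection lies in
$I_1$, and the path stays in the image.

Thus $f$ maps geodesics to local geodesics. As $Z$ is $\CAT(-1)$, the map
$f$ is injective, and (iii) follows.
\end{proof}

\medskip
\paragraph{\bf Three kinds of sparse presentations.}
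The first lemma is a variant of the construction of Kazhdan groups from
random permutations in \cite{Zuk}.

\begin{lem}\label{kazhdan}
For every $g$ there is a triangular presentation of girth at least $g$
such that the normalized Laplacian on the link of its presentation complex
has spectral gap greater than $1/2$. The group it presents has property
\textup{(T)}.
\end{lem}

\begin{proof}
Choose independent uniformly random permutations $\sigma_{j,r}$ of
$\{1,\dots,n\}$ for $1\le j\le16$ and $r\in\Z/3$. Consider the
presentation
$$
\langle\, y_1,\dots,y_n\mid
y_{\sigma_{j,0}(i)}\,y_{\sigma_{j,1}(i)}\,y_{\sigma_{j,2}(i)}
\ \ (1\le i\le n,\ 1\le j\le 16)\,\rangle .
$$
Its incidence graph is a random $n$--fold cover of a fixed connected
multigraph without loops, and it contains a cycle. The numbers of short
cycles in such covers are asymptotically independent Poisson variables
\cite{GJR}. So the girth is at least $g$ with probability bounded away
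from zero as $n\to\infty$.

The link is a $48$--regular bipartite graph. Its bipartite adjacency
matrix is the sum of the matrices of the permutations
$\sigma_{j,r+1}\sigma_{j,r}^{-1}$. For fixed $r$ these $16$ permutations
are independent and uniform. By \cite{BC}, the norm of their sum on the
orthogonal complement of the constants converges in probability to
$2\sqrt{15}<8$. So with probability tending to $1$ the second eigenvalue
of the link is less than $24$. Property (T) follows from the spectral
criterion \cite{BS,Zuk}.
\end{proof}

The {\it edge presentation} of a simplicial $2$--complex $K$ has the edges
of $K$ as generators and the boundaries of the triangles as relators. If
$K$ is connected, it presents the free product of $\pi_1K$ with a free
group.

\begin{lem}\label{fine}
Let $K$ be a finite connected piecewise hyperbolic locally $\CAT(-1)$
$2$--complex. Then $K$ has a subdivision whose edge presentation is sparse
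for a suitable choice of lengths. If $\Theta\subset K$ is a connected
locally convex subgraph, we can also arrange that distinct edges of the
subdivided graph $\Theta$ are at distance greater than $\pi$ in the
incidence graph.
\end{lem}

\begin{proof}
We may assume that $K$ is simplicial. For $0\le c\le1$, let $K_c$ be
obtained by replacing each triangle with the triangle of curvature $-c^2$
having the same side lengths. No angle decreases, so $K_c$ is locally
$\CAT(-c^2)$ and $\Theta$ is locally convex in $K_c$.

The complex $K_0$ has a subdivision into acute triangles
(\cite{BZ}; see \cite{Bru} for arbitrary $2$--complexes). Choose $\eta>0$
such that all its angles are less than $\pi/2-\eta$. Subdividing each
triangle into $k^2$ similar ones, with $k$ large, we achieve the
following. Every closed chain of at most $2\pi/\eta$ triangles lifts to a
closed chain in the universal cover, and no chain of at most $2\pi/\eta$
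triangles in the universal cover joins distinct components of the preimage
of $\Theta$.

For small $c>0$ this subdivision is realized in $K_c$ by geodesic
triangles of almost the same shapes. Each contains its circumcenter in its
interior. If $2a_e$ is the angle that a side $e$ subtends at the
circumcenter and $\rho$ is the circumradius, then $a_e<\pi/2-\eta$ and
$$
\sinh(c|e|/2)=\sinh(c\rho)\sin a_e .
$$
Put $\ell(e)=\sinh(c|e|/2)$, which is at most $1$ for small $c$. The three
numbers $a_e$ add up to $\pi$, so they are the angles of the Euclidean
triangle with sides $\ell(e)$. In particular, all edges of the incidence
graph are longer than $\eta$.

Draw the incidence graph in $K_c$ by joining each circumcenter to the
midpoints of the sides. An embedded path in it is locally geodesic at the
midpoints. At a circumcenter, when passing from $e$ to $e'$, it has
exterior angle $\pi-a_e-a_{e'}$. Hence the length, in the incidence graph,
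of an embedded cycle or of an embedded path between midpoints is the sum
of its exterior angles.

In a $\CAT(-c^2)$ space, a geodesic polygon with distinct vertices and
with some angle in $(0,\pi)$ has exterior angle sum greater than $2\pi$.
Indeed, cut it into triangles by the diagonals from a neighbor of that
corner; one of the triangles is nondegenerate and has angle sum less than
$\pi$. A cycle of length at most $2\pi$ in the incidence graph would lift
to a polygon violating this inequality. A shortest path of length at most
$\pi$ between distinct edges of $\Theta$ would lift to a path with both
ends on one convex lift of $\Theta$. Closing it up inside that lift adds
two right angles, and again the inequality is violated.
\end{proof}

\begin{lem}\label{tie}
There is a sparse presentation with two generators of length $1$ that are
far apart, but have the same image in every finite quotient of the group.
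\end{lem}

\begin{proof}
Sandhu and Thom \cite{ST} construct a finite piecewise hyperbolic locally
$\CAT(-1)$ $2$--complex $K$ and a finite family of loops in it, called
rectangles. Each rectangle consists of four distinct edges, whose union is
locally convex by \cite[Lemma 4.1]{ST}. Applied to the regular action of a
finite quotient of $\pi_1K$, \cite[Theorem 3.1]{ST} shows that some
rectangle dies in that quotient. Taking products of quotients, we see that
one rectangle $w$ dies in all finite quotients.

Apply Lemma \ref{fine} to $K$ and to the union $\Theta$ of the edges of
$w$. Let $e$ be an edge of the subdivided graph $\Theta$; it occurs
exactly once in $w$. Take two copies of the edge presentation, and
identify the two copies of each edge of $\Theta$ other than $e$. The two
copies $e,e'$ of $e$ then agree in every finite quotient. A path from $e$
to $e'$ in the incidence graph, or a cycle not contained in one copy,
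includes two paths each of which joins distinct edges of $\Theta$ within
one copy. So the presentation is sparse and $e,e'$ are far apart.

Add generators $x,x',y$ of length $1$ and relators $eyx^{-1}$ and
$e'yx'^{-1}$. This attaches a tree to the incidence graph along $e$ and
$e'$, so the presentation is still sparse, and $x=x'$ in every finite
quotient. Finally, take a long chain of copies of this presentation,
identifying $x'$ in each copy with $x$ in the next. The two ends of the
chain are as required.
\end{proof}

We call such a presentation a {\it tie}, and the two generators its
{\it ends}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $m$ be given by Theorem \ref{key} and put $g=14(m+2)$. Let $H'$ be a
Kazhdan group given by Lemma \ref{kazhdan} for this $g$. Give all
generators of $H$ and $H'$ length $1$. The edges of the two incidence
graphs have length $\pi/6$, so both presentations are sparse. A shortest
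cycle in a graph is isometrically embedded. Hence each presentation has
$m+2$ generators that are pairwise at least $14$ edges apart, and so far
apart. Identify these two lists of generators, and call the result
$x_1,\dots,x_{m+2}$.

For each $i\le m+1$ add a tie with ends $x_i$ and $x_{i+1}$. Add one more
tie with ends $x_1$ and $x_2^{-1}$, and the relator $x_mx_{m+1}x_{m+2}$.
Denote the resulting presentation by $\PP_2$. Its incidence graph is a
union of sparse graphs glued along the vertices $x_i$. In each of them,
except for the tripod of the last relator, distinct vertices $x_i$ are far
apart. Therefore $\PP_2$ is sparse and $x_1,\dots,x_m$ are pairwise far
apart in it. By Lemma \ref{fine} there is a sparse presentation $\PP_1$ of
the free product of $L$ with a free group.

Apply Theorem \ref{key} to $\PP_1\sqcup\PP_2$. We obtain (\ref{seq}) with
$G$ hyperbolic, and (b) holds. By (b), $N$ is torsion--free, and hence so
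is $G$. The group $L$ embeds into $N$ by (iii). By (ii), both $H$ and $H'$
map onto $N$, so $N$ has property (T). In a finite quotient of $N$, all
the $\xi(x_i)$ have the same image $x$, and $x^2=x^3=1$. So the quotient
is trivial. This proves (a)--(d).

For (e) we repeat the argument of \cite[Theorem 1.1(e)]{BO}. Since $N$ is
a non--cyclic subgroup of a torsion--free hyperbolic group, its
centralizer is trivial, and conjugation embeds $G$ into $\Aut(N)$. By the
Bestvina--Paulin rescaling argument \cite{Pau}, a Kazhdan group has only
finitely many conjugacy classes of embeddings into a hyperbolic group.
Applying this to the compositions of the inclusion $N\to G$ with
automorphisms of $N$, we see that $G$ has finite index in $\Aut(N)$.
Dividing by $N$ gives (e).
\end{proof}

\section{Applications}

In this section $N$ and $G$ are the groups constructed in the proof of
Theorem \ref{main}.

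\medskip
\paragraph{\bf Non--hyperbolic Kazhdan groups of finite type.}
It was a long--standing question whether a group of finite type without
Baumslag--Solitar subgroups must be hyperbolic. It was answered negatively
in \cite{IMM}. The answer remains negative for Kazhdan groups.

\begin{cor}
There is a group of finite type with property \textup{(T)} that has no
Baumslag--Solitar subgroups and is not hyperbolic. Its automorphism group
is hyperbolic, and its outer automorphism group is infinite.
\end{cor}

\begin{proof}
The group $N$ lies in a hyperbolic group, so it has no Baumslag--Solitar
subgroups. By (e), $\Aut(N)$ contains $G$ with finite index and $\Out(N)$
is infinite. A hyperbolic Kazhdan group has finite outer automorphism
group \cite{Pau}, so $N$ is not hyperbolic.
\end{proof}

Finitely presented Kazhdan groups with infinite outer automorphism group
were first found by Cornulier \cite{Cor}. His examples contain $\Z^2$, and
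so do not embed into hyperbolic groups.

\medskip
\paragraph{\bf Prescribing linear representations.}
In \cite[Theorem 3.1]{BO} the Rips kernel is chosen so as to be invisible
to representations of one fixed dimension. For $Q=\Z$, a kernel of finite
type can be invisible in all dimensions at once.

\begin{cor}
Every homomorphism from $G$ to a finite group, and every finite
dimensional linear representation of $G$ over a field, factors through
$G\to\Z$.
\end{cor}

\begin{proof}
Finitely generated linear groups are residually finite, so this follows
from (d).
\end{proof}

\begin{rem}
The argument of \cite[Section 5]{ST} shows that in every sofic quotient of
their group some rectangle dies. Hence ``finite'' may be replaced by
``sofic'' in Lemma \ref{tie}, and $N$ can be chosen to have no nontrivial
sofic quotients.
\end{rem}

\medskip
\paragraph{\bf Prescribing minimal actions.}
An isometric action on a $\CAT(0)$ space is {\it minimal} if it preserves
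no proper nonempty convex subset. The following is a finite type version
of \cite[Corollary 3.3]{BO}, with the same proof.

\begin{cor}
Every minimal isometric action of $G$ on an $\R$--tree, an affine Hilbert
space or a Hadamard manifold factors through $G\to\Z$.
\end{cor}

\begin{proof}
The group $H'$ of Lemma \ref{kazhdan} has a fixed point whenever it acts
on such a space. In the first two cases this follows from property (T),
and in the third from the spectral gap of its link \cite{IN}. So its
quotient $N$ has a nonempty fixed set. This set is convex and
$G$--invariant, and is therefore the whole space.
\end{proof}

\begin{quest}\label{q}
Does every non--elementary torsion--free hyperbolic group $H$ have an
infinite quotient $N$ of finite type such that some semidirect product
$N\rtimes\Z$ is hyperbolic? Which groups $Q$ can replace $\Z$ in Theorem
\ref{main}?
\end{quest}

\begin{thebibliography}{99}

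\bibitem{BS} W.~Ballmann, J.~\'Swi\c{a}tkowski, On $L^2$--cohomology and
property (T) for automorphism groups of polyhedral cell complexes,
{\it Geom. Funct. Anal.} {\bf 7} (1997), 615--645.

\bibitem{BO} I.~Belegradek, D.~Osin, Rips construction and Kazhdan
property (T), {\it Groups Geom. Dyn.} {\bf 2} (2008), 1--12.

\bibitem{Bie} R.~Bieri, Normal subgroups in duality groups and in groups
of cohomological dimension 2, {\it J. Pure Appl. Algebra} {\bf 7} (1976),
35--51.

\bibitem{BC} C.~Bordenave, B.~Collins, Eigenvalues of random lifts and
polynomials of random permutation matrices, {\it Ann. of Math.} {\bf 190}
(2019), 811--875.

\bibitem{Bra} N.~Brady, Branched coverings of cubical complexes and
subgroups of hyperbolic groups, {\it J. London Math. Soc.} {\bf 60}
(1999), 461--480.

\bibitem{BH} M.~Bridson, A.~Haefliger, {\it Metric spaces of non--positive
curvature}, Springer, 1999.

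\bibitem{Bru} F.~Brunck, Acute triangulation of constant curvature
polygonal complexes, arXiv:2210.08597.

\bibitem{BZ} Yu.~Burago, V.~Zalgaller, Polyhedral embedding of a net,
{\it Vestnik Leningrad. Univ.} {\bf 15} (1960), 66--80.

\bibitem{Cor} Y.~de~Cornulier, Finitely presentable, non--Hopfian groups
with Kazhdan's property (T) and infinite outer automorphism group,
{\it Proc. Amer. Math. Soc.} {\bf 135} (2007), 951--959.

\bibitem{GJR} C.~Greenhill, S.~Janson, A.~Ruci\'nski, On the number of
perfect matchings in random lifts, {\it Combin. Probab. Comput.} {\bf 19}
(2010), 791--817.

\bibitem{GM} D.~Groves, J.~F.~Manning, Special IMM groups, {\it Bull.
London Math. Soc.} {\bf 55} (2023).

\bibitem{Guo} L.~Guo, Infinitely many commensurability classes of
hyperbolic 7--manifolds that fiber over the circle, arXiv:2611.30871.

\bibitem{Hae} A.~Haefliger, Extension of complexes of groups, {\it Ann.
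Inst. Fourier} {\bf 42} (1992), 275--311.

\bibitem{IMM} G.~Italiano, B.~Martelli, M.~Migliorini, Hyperbolic
5--manifolds that fiber over $S^1$, {\it Invent. Math.} {\bf 231} (2023),
1--38.

\bibitem{IMN} G.~Italiano, M.~Migliorini, A.~Ng, Improved algebraic
fibrations of high--dimensional hyperbolic groups, arXiv:2606.05091.

\bibitem{IN} H.~Izeki, S.~Nayatani, Combinatorial harmonic maps and
discrete--group actions on Hadamard spaces, {\it Geom. Dedicata} {\bf 114}
(2005), 147--188.

\bibitem{LP} C.~Llosa Isenrich, P.~Py, Subgroups of hyperbolic groups,
finiteness properties and complex hyperbolic lattices, {\it Invent. Math.}
{\bf 235} (2024), 233--254.

\bibitem{Mar} B.~Martelli, A 4--dimensional pseudo--Anosov homeomorphism,
arXiv:2511.10530.

\bibitem{M1} A.~Martin, Non--positively curved complexes of groups and
boundaries, {\it Geom. Topol.} {\bf 18} (2014), 31--102.

\bibitem{M2} A.~Martin, Complexes of groups and geometric small
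cancellation over graphs of groups, arXiv:1306.6847.

\bibitem{OW} Y.~Ollivier, D.~Wise, Kazhdan groups with infinite outer
automorphism group, {\it Trans. Amer. Math. Soc.} {\bf 359} (2007),
1959--1976.

\bibitem{OAI} OpenAI, A torsion--free hyperbolic group that is not
residually finite, preprint (2026), github.com/openai/math.

\bibitem{Osin} D.~Osin, Peripheral fillings of relatively hyperbolic
groups, {\it Invent. Math.} {\bf 167} (2007), 295--326.

\bibitem{Pau} F.~Paulin, Outer automorphisms of hyperbolic groups and
small actions on $\R$--trees, in {\it Arboreal group theory}, Springer,
1991, 331--343.

\bibitem{Rips} E.~Rips, Subgroups of small cancellation groups, {\it Bull.
London Math. Soc.} {\bf 14} (1982), 45--47.

\bibitem{ST} H.~Sandhu, A.~Thom, An example of a non--sofic hyperbolic
group, arXiv:2610.24836.

\bibitem{Zuk} A.~\.Zuk, Property (T) and Kazhdan constants for discrete
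groups, {\it Geom. Funct. Anal.} {\bf 13} (2003), 643--670.

\end{thebibliography}

\end{document}
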